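\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\TT{\mathbb{T}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cU{\mathcal{U}}
\def\cI{\mathcal{I}}
\def\ee{\mathbf{e}}
\def\pp{\mathfrak{p}}
\def\ii{\mathrm{i}}
\def\Re{\operatorname{Re}}

\title{Circular coplanar planetary motions in the wandering set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Following a question of Herman, F\'ejoz, Guardia, Kaloshin and Rold\'an conjectured that, for small planetary masses, the wandering set of the $N$-body problem accumulates on the circular coplanar Keplerian motions. We prove this for five or more planets and arbitrary mass ratios, including equal masses. In fact the wandering set contains exactly circular initial conditions. All the circles but the last can be prescribed with any precision, while the last one is large. The last planet is sent onto a hyperbola without any close encounter, in a time which is polynomial in the inverse of the masses. The energy comes from two three-planet resonances, which produce chaos at zero eccentricity.
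\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{On the wandering set of the planetary problem}

Consider $n+1$ bodies in $\RR^3$, with center of mass at the origin, which obey Newton's equations
\begin{equation}\label{eq:newton}
\ddot q_j=\sum_{i\neq j}\mathsf m_i\frac{q_i-q_j}{|q_i-q_j|^3},\qquad 0\le j\le n.
\end{equation}
In the planetary problem the Sun has mass $\mathsf m_0=1$ and the planets have masses $\mathsf m_j=\rho m_j$, where $m_1,\dots,m_n>0$ are fixed and $\rho$ is small. A nonempty open subset of the phase space is a \emph{wandering domain} if, after some time, no solution issued from it ever returns to it. The \emph{wandering set} is the union of the wandering domains.

The classical stability theorems apply near circular, coplanar, prograde motions. There the conservation of angular momentum bounds the eccentricities and inclinations as long as the semimajor axes do not move. Moreover, invariant tori fill a set of positive measure \cite{Arnold63,Fejoz04,CP}. Arnold \cite{Arnold64} nevertheless expected instability between the tori. Herman \cite{Herman} asked whether the wandering set is dense. As a first step, he asked whether for small masses there are wandering domains in any neighborhood of given circular coplanar orbits. The problem was later formulated as follows.

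\begin{conjecture}[{\cite[Conjecture 1.2]{FGKR}}]
If the masses of the planets are small enough, the wandering set accumulates on the set of circular, coplanar, Keplerian motions.
\end{conjecture}

The closest results are due to Clarke, Fejoz and Guardia, and concern the spatial problem with three planets. They obtain a large drift of an eccentricity and an inclination \cite{CFG1}, and of the outer semimajor axis over a bounded range \cite{CFG2}. In both cases the two inner planets have a large mutual inclination. The paper \cite{CFG1} also proves a weak local version of Herman's statement for the secular system, with non-recurrent orbits instead of wandering ones. In the restricted elliptic three-body problem, drift along a mean motion resonance is known under numerically supported hypotheses \cite{FGKR,GKMR}. Transitions between bounded and unbounded motion have been constructed near parabolic orbits \cite{GMPS}. None of these works gives a wandering point near the circular coplanar motions.

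In this article we prove the conjecture for $n\ge5$ and all $m_1,\dots,m_n$.

\subsection{Main results}

The $j$-th Jacobi vector joins the center of mass of bodies $0,\dots,j-1$ to body $j$. We call an initial condition \emph{circular} if every Jacobi vector, together with its velocity, defines a counterclockwise circular orbit in the horizontal plane for the Kepler problem with mass $\mathsf m_0+\dots+\mathsf m_j$. Such an initial condition is determined by $n$ radii and $n$ longitudes.

\begin{theorem}[Main theorem]\label{thm:main}
Let $n\geq5$ and $m_1,\dots,m_n>0$. Fix radii $0<a_1^0<\dots<a_{n-1}^0$, longitudes $\lambda_1^0,\dots,\lambda_n^0$ and $\delta>0$. For every sufficiently small $\rho>0$ there is a circular initial condition with the following properties.
\begin{enumerate}
\item Its longitudes and its first $n-1$ radii are $\delta$-close to the prescribed ones. Its last radius is $\rho^{-10}$.
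\item It has a neighborhood $\mathcal W$ in the phase space of \eqref{eq:newton} which is a wandering domain.
\item There are $c,t_*>0$ such that every solution issued from $\mathcal W$ satisfies $\max_j|q_j(t)|\geq ct$ for $t\ge t_*$, as long as it is defined.
\end{enumerate}
\end{theorem}

We add a few comments.
\begin{itemize}
\item The initial eccentricities and inclinations are exactly zero. So, for fixed small masses, the wandering set contains a relatively open set of circular initial conditions. This implies the conjecture.

\item No planet needs to be lighter than the others. The threshold on $\rho$ depends on the mass ratios, on the radii and on $\delta$.

\item The mechanism involves no close encounter. The last planet reaches a hyperbolic orbit in time $O(\rho^{-81})$. Meanwhile the other planets keep eccentricities $O(\rho)$, and their semimajor axes change by $O(\rho)$; see Theorem \ref{thm:detailed}. The exponents are not optimal.

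\item The orbit of the last planet is circular with respect to the center of mass of the other bodies, so this planet is initially bound.

\item The conjecture for two, three or four planets is not settled here. Neither is Herman's question with \emph{all} the radii fixed independently of $\rho$ (see \cite[Conjecture 3]{CFG1}).
\end{itemize}

\subsection{Remark on the size of the last orbit}

If all the radii and mass ratios are fixed, nearly circular and coplanar motions are stable for a time which is exponentially long in a power of $1/\rho$ \cite{Niederman}. An ejection in polynomial time therefore requires the radii to depend on $\rho$. Theorem \ref{thm:main} shows that it is enough to let one of them do so.

\subsection{Main ideas of the proof of Theorem \ref{thm:main}}

The orbits which we construct are planar. We call the first $d=n-1$ planets \emph{inner}. There are three time scales.
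\begin{itemize}
\item The inner planets revolve in a time of order $1$.
\item Their pericenters, and two resonant combinations of their longitudes, move in a time of order $\rho^{-1}$.
\item The last planet initially revolves in a time of order $\rho^{-15}$.
\end{itemize}
The device of making the outer mean motion slower than the slow dynamics of the inner planets is used in \cite{CFG2}.

We place planets $1,2,3$ in a resonance $p\omega_1-(p+q)\omega_2+q\omega_3=0$ between their mean motions, and planets $2,3,4$ in a second resonance of the same kind. Such resonances are dense. They act at second order in $\rho$, and their strength does not vanish with the eccentricities. Their role in closely packed systems has been studied in astronomy \cite{Quillen,PPDJ}. In Section \ref{sec:resonant} we bound their coefficients from below. In Section \ref{sec:horseshoe} we deduce that the resonant Hamiltonian has a horseshoe. It contains two periodic orbits along which the inner system has different mean quadrupole moments.

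We follow the orbit with the larger moment while the last planet falls, and the other one while it recedes. The last planet then gains energy at each revolution. This switching between two periodic orbits is the mechanism of Gelfreich and Turaev \cite{GT}; see also \cite{BT}. It is implemented in Section \ref{sec:shadowing}.

The main difficulty is that about $\rho^{-22}$ revolutions are needed, and a direct bound on the tidal torque over such a time would allow the inner eccentricities to become large. In Section \ref{sec:drift} we show that, near each of the two periodic orbits, the torque is a time derivative up to a very small error. Section \ref{sec:proof} concludes the proof. It uses an escape criterion, proved in Appendix \ref{app:escape}, which needs no information on the later fate of the inner planets.

\section{Main result in Poincar\'e coordinates}

\subsection{The coordinates}

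We identify the plane with $\mathbb C$. For $j\le d$, let $x_j=q_j-q_0$, and let $\rho y_j$ be the momentum of planet $j$ relative to the center of mass of bodies $0,\dots,d$. Let $X=re^{\ii v}$ be the last Jacobi vector, $M=1+O(\rho)$ the total mass, and $\mu=m_n(M-\rho m_n)/M$. After dividing the momenta and the energy by $\rho$, the Hamiltonian is
\begin{equation}\label{eq:H}
H=H_0+\rho H_1+\frac{|Y|^2}{2\mu}-\mu M\Big(\frac1r+\rho\,\Phi\Big),
\end{equation}
where $Y=\mu\dot X$ and
\[
H_0=\sum_{j\le d}\Big(\frac{|y_j|^2}{2m_j}-\frac{m_j}{|x_j|}\Big),\qquad
H_1=\frac12\Big|\sum_{j\le d}y_j\Big|^2-\sum_{i<j\le d}\frac{m_im_j}{|x_i-x_j|}.
\]
The function $\Phi$ is real analytic in $(x,1/r,v,\rho)$. Its expansion in Legendre polynomials gives
\begin{equation}\label{eq:Q}
\Phi=\frac{Q}{r^3}+O(r^{-4}),\qquad Q=Q_0+\Re(Q_2e^{-2\ii v}),
\end{equation}
where $Q_0=\frac14\sum m_j|x_j|^2+O(\rho)$ and $Q_2=\frac34\sum m_jx_j^2+O(\rho)$ are quadratic forms in $x$.

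For the inner planets we use the Poincar\'e coordinates of $H_0$. These are the mean longitudes $\lambda_j$, the actions $\Lambda_j=m_j\sqrt{a_j}$, and
\[
z_j=\Lambda_j^{1/2}\Big(1-\sqrt{1-e_j^2}\Big)^{1/2}e^{\ii\varpi_j},
\]
where $a_j,e_j,\varpi_j$ are the semimajor axis, the eccentricity and the longitude of the pericenter. They are analytic near $z=0$, with $\{\lambda_j,\Lambda_j\}=1$ and $\{z_j,\bar z_j\}=-\ii$. The mean motions are $\omega_j=a_j^{-3/2}$. A rotation of angle $\psi$ acts by $\lambda_j\mapsto\lambda_j+\psi$ and $z_j\mapsto e^{\ii\psi}z_j$.

For the last planet we use the angle $v$, the angular momentum $G$ and the eccentricity vector $\ee$:
\[
G=r^2\dot v,\qquad \ee=-\frac{\ii G}{M}\dot X-e^{\ii v},\qquad \pp=\frac{G^2}M,\qquad U=\frac\pp r=1+\Re(\ee\, e^{-\ii v}).
\]
These variables are regular for circular, parabolic and hyperbolic orbits alike. We have
\begin{equation}\label{eq:kepler}
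\dot v=\frac{GU^2}{\pp^2},\qquad \dot r^2=\frac M\pp\big(|\ee|^2-(U-1)^2\big).
\end{equation}
For $|\ee|\le2$, the equation $\ddot X=M\nabla(1/r+\rho\Phi)$ gives
\begin{align}
\frac{dG}{dv}&=\frac{\rho M}{G\pp}\Big[U\,\partial_vQ+O(\pp^{-1})\Big],\label{eq:G}\\
\frac{d\ee}{dv}&=\frac{\rho}{\pp^2}\Big[3\ii U^2Q\,e^{\ii v}+U\big((1+U)e^{\ii v}+\ee\big)\partial_vQ+O(\pp^{-1})\Big].\label{eq:e}
\end{align}
Both $H$ and the total angular momentum
\begin{equation}\label{eq:C}
\sum_j\Lambda_j-|z|^2+\mu G
\end{equation}
are conserved.

\subsection{Ejection of the last planet}

Theorem \ref{thm:main} will follow from the next statement, which concerns a finite interval of time.

\begin{theorem}\label{thm:detailed}
Under the hypotheses of Theorem \ref{thm:main}, there is $c>0$ such that the following holds for every small $\rho$. There is a solution whose initial condition is circular and satisfies item 1 of Theorem \ref{thm:main}, and there are times $t_1=O(\rho^{-81})$ and $t_2=t_1+\rho^{-n-53}$, such that:
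\begin{enumerate}
\item on $[0,t_2]$ we have $z=O(\rho)$, $\Lambda-\Lambda(0)=O(\rho)$ and $r\ge\rho^{-10}/4$;
\item on $[t_1,t_2]$ we have $|\ee|>1$, $r\geq\rho^{-11}/2$ and $\dot r\geq c\rho^{16}$.
\end{enumerate}
\end{theorem}

\section{Computation of the resonant Hamiltonian}\label{sec:resonant}

\subsection{Choice of the semimajor axes}\label{sec:choice}

Let $h_1(\Lambda,z)$ be the average of $H_1$ over $\lambda\in\TT^d$. By the Laplace--Lagrange theory \cite[Chapter 7]{MD},
\[
h_1(\Lambda,z)=h_1(\Lambda,0)-\bar z\cdot Sz+O(|z|^4),\qquad
S_{jj}=\sum_{i\ne j}\frac{c_{ij}^{(1)}}{\Lambda_j},\qquad S_{ij}=-\frac{c^{(2)}_{ij}}{\sqrt{\Lambda_i\Lambda_j}}.
\]
Here $c_{ij}^{(l)}=c_{ji}^{(l)}=m_im_j\,\alpha\, b_{3/2}^{(l)}(\alpha)/(4a_j)$ for $\alpha=a_i/a_j<1$. The Laplace coefficients satisfy $b^{(1)}_{3/2}>b^{(2)}_{3/2}>0$, and $b^{(1)}_{3/2}\sim3\alpha$ as $\alpha\to0$. So $S$ is positive definite. Let $g=(g_1,\dots,g_d)$ be its eigenvalues. For $k\in\ZZ^d$ we write $|k|=\sum|k_j|$.

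\begin{lemma}\label{lem:secular}
For an open dense set of radii $a_1<\dots<a_d$, we have $k\cdot g\ne0$ whenever $0<|k|\le9$.
\end{lemma}

\begin{proof}
The product of these numbers $k\cdot g$ is a symmetric polynomial in the eigenvalues, hence an analytic function of the radii. So it suffices to find one set of radii for which consecutive eigenvalues have ratio larger than $10$.

For two planets and $a_2\to\infty$, the larger eigenvalue is at least $S_{11}\asymp a_2^{-3}$, and the smaller one is at most $S_{22}\asymp a_2^{-7/2}$. If we add a planet and send it to infinity, the matrix stays positive definite and tends to the previous one bordered by zeros. We conclude by induction.
\end{proof}

After a small change, we may assume that $a^0$ belongs to this set. Let $\omega^0$ be the corresponding mean motions. For a large integer $N$, choose four distinct primes such that, as $N\to\infty$,
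\[
p_1\sim\frac N{\omega_1^0-\omega_2^0},\qquad q_1\sim\frac N{\omega_2^0-\omega_3^0},\qquad
p_2\sim\frac {RN}{\omega_2^0-\omega_3^0},\qquad q_2\sim\frac {RN}{\omega_3^0-\omega_4^0}.
\]
This is possible by the prime number theorem. We also require that $q_1$ does not divide $p_2+q_2$, which excludes at most one candidate for $q_1$. Set
\[
k^1=(p_1,-p_1-q_1,q_1,0,0,\dots,0),\qquad k^2=(0,p_2,-p_2-q_2,q_2,0,\dots,0),\qquad\cL=\ZZ k^1+\ZZ k^2.
\]
The minors $p_1p_2$ and $q_1q_2$ are coprime, so $k^1,k^2$ extend to a basis $k^1,\dots,k^d$ of $\ZZ^d$.

Almost every vector $\omega$ orthogonal to $\cL$ satisfies
\begin{equation}\label{eq:dioph}
|k\cdot\omega|\geq\gamma|k|^{-d}\qquad\text{for all }k\in\ZZ^d\setminus\cL,
\end{equation}
for some $\gamma>0$. For each $N$ we choose such a vector, with $\omega\to\omega^0$ as $N\to\infty$. From now on $a_j$ and $\Lambda^*$ denote the corresponding radii and actions. The constant $R$ is fixed so large that $p_2>p_1+q_1$ and that $w_2/w_1$ is exponentially small in $N$, where
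\[
w_1=(a_1/a_2)^{p_1}(a_2/a_3)^{q_1},\qquad w_2=(a_2/a_3)^{p_2}(a_3/a_4)^{q_2}.
\]

We will use three properties of $\cL$.
\begin{itemize}
\item[(L1)] Every $k\in\cL$ satisfies $\sum k_j=0$ and $k\cdot\omega=0$. So a nonzero $k\in\cL$ has at least three nonzero entries.
\item[(L2)] Suppose $k=jk^1+lk^2$, with $jl\ne0$, has only three nonzero entries. Then $j(p_1+q_1)=lp_2$ or $jq_1=l(p_2+q_2)$. Hence $p_2\mid j$ or $q_1\mid l$, and $|k|\geq cN^2$.
\item[(L3)] Every nonzero $k\in\cL$ has $|k|\ge cN$. By Weyl's criterion, the torus $\{k^1\cdot\lambda=k^2\cdot\lambda=0\}$ is $\delta/4$-dense in $\TT^d$ when $N$ is large.
\end{itemize}
The integer $N$ is fixed in Section \ref{sec:horseshoe}, independently of $\rho$.

\subsection{Averaging of the fast angles}

Define resonant angles $\theta$, fast angles $\varphi$ and actions $I,J$ by
\[
\theta_a=k^a\cdot\lambda\ \ (a=1,2),\qquad\varphi_b=k^b\cdot\lambda\ \ (b\geq3),\qquad
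\Lambda=\Lambda^*+\rho\,(I_1k^1+I_2k^2)+\sum_{b\ge3}J_bk^b.
\]
Thus $\rho I$ is conjugate to $\theta$, and $J$ is conjugate to $\varphi$. We denote by $\langle f\rangle$ the average of $f$ over $\varphi$. Set
\[
L=n+82,\qquad K=L+30.
\]

\begin{lemma}\label{lem:nf}
There is an analytic symplectic change of the inner variables, $O(\rho)$-close to the identity on a fixed neighborhood of $\{\Lambda=\Lambda^*,\,z=0\}$, which commutes with rotations, preserves $\sum\Lambda_j-|z|^2$, and has the following properties in the region $\Lambda-\Lambda^*=O(\rho)$.
\begin{enumerate}
\item In the new variables, $H_0+\rho H_1=\overline H+O(\rho^K)$ in the $C^2$ norm, where
\[
\overline H=H_0(\Lambda)+\rho h_1(\Lambda,z)+\rho^2h_2(\Lambda,\theta,z)+\cdots
\]
is a polynomial in $\rho$ with analytic coefficients which do not depend on $\varphi$.
\item For every analytic function $f$ of $\rho$ and the inner variables, there is a function $S_f$, bounded in $C^1$, such that $f-\langle f\rangle=\{S_f,\overline H\}+O(\rho^K)$.
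\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:dioph}, the operator $\omega\cdot\partial_\lambda$ can be inverted on analytic functions with $\langle f\rangle=0$, at the price of a small loss of domain. We can therefore solve $\{\chi,H_0\}=f-\langle f\rangle$ up to $O(|\Lambda-\Lambda^*|^{K+2})$, degree by degree in $\Lambda-\Lambda^*$. Apply this successively at the orders $\rho,\dots,\rho^{K+1}$, and compose the time-one maps of the generating functions $\rho^j\chi_j$. These functions are invariant under rotations. The remainder is analytic and is $O((\rho+|\Lambda-\Lambda^*|)^{K+2})$. This gives item 1.

The operator $\{\cdot,\overline H\}-\omega\cdot\partial_\lambda$ commutes with averaging, and it raises the order of vanishing in $(\rho,\Lambda-\Lambda^*)$ by at least one. A finite iteration gives item 2.
\end{proof}

We keep the same letters for the new variables. By (L1), a common translation of the $\lambda_j$ changes only $\varphi$. The rotational symmetry then implies that $\overline H$ and $\langle Q_0\rangle$ are invariant under $z\mapsto e^{\ii\psi}z$, and that
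\begin{equation}\label{eq:charge}
\langle Q_2\rangle(e^{\ii\psi}z)=e^{2\ii\psi}\langle Q_2\rangle(z).
\end{equation}

For bounded $I$ and $J=O(\rho^2)$, Taylor's formula gives
\begin{equation}\label{eq:Hbar}
\overline H=\mathrm{const}+\rho^2\,\cH(\theta,I)+O(\rho^3+|J|+\rho|z|^2).
\end{equation}
After a constant translation of $I$, which removes the linear term coming from $h_1$, the \emph{resonant Hamiltonian} is
\begin{equation}\label{eq:cH}
\cH=-\frac12\,I\cdot DI+V(\theta),\qquad D_{ab}=\sum_j\frac{3k_j^ak_j^b}{m_ja_j^2},\qquad V(\theta)=h_2(\Lambda^*,\theta,0).
\end{equation}

We also need $\langle Q_0\rangle$. Its term of order zero in $\rho$ is $\frac14\sum m_j(\Lambda_j/m_j)^4+O(|z|^2)$, whose derivative in $\Lambda_j$ at $(\Lambda^*,0)$ is $1/\omega_j$. The harmonics of the term of order $\rho$ in $Q_0$, including those created by $\chi_1$, involve at most two planets. By (L1), their average does not depend on $\theta$. Hence, for $z=O(\rho)$ and $J=O(\rho^2)$,
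\begin{equation}\label{eq:Q0}
\langle Q_0\rangle=Q_*+\rho\,\ell(I)+O(\rho^2),\qquad \ell(I)=\ell_1I_1+\ell_2I_2,\qquad\ell_a=\sum_j\frac{k^a_j}{\omega_j},
\end{equation}
where $Q_*=O(1)$ depends only on $\rho$.

\subsection{The coefficients of the three-planet resonances}

In this subsection the constants are uniform in $N$.

\begin{proposition}\label{prop:V}
Up to an additive constant,
\[
V=A\cos\theta_1+V_0(\theta_1)+B\cos\theta_2+V_1(\theta_1,\theta_2),
\]
where $A,B\neq0$ for large $N$. As $N\to\infty$ we have $B/A\to0$, and $V_0/A\to0$ and $V_1/B\to0$ in every $C^s$ norm.
\end{proposition}

\begin{proof}
Write $H_1=\sum H_{1,k}(\Lambda,z)e^{\ii k\cdot\lambda}$. Up to an irrelevant Taylor remainder,
\[
\chi_1=\sum_{k\ne0}\frac{H_{1,k}\,e^{\ii k\cdot\lambda}}{\ii\, k\cdot\partial_\Lambda H_0},\qquad h_2=\frac12\big\langle\{H_1,\chi_1\}\big\rangle.
\]
Each term of $H_1$ involves at most two planets, and two terms with no planet in common commute. By (L1), every nonconstant harmonic $V_ke^{\ii k\cdot\lambda}$ of $V$ involves exactly three planets. The corresponding entries of $k$ are $\pm(p,-p-q,q)$ with $p,q>0$. The relation $k\cdot\omega=0$ gives $p\asymp q\asymp|k|\ge cN$.

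Only the terms of degree at most one in $z$ contribute to $V$. In the kinetic part of $H_1$, the harmonics of those terms have entries of size at most $2$. So this part does not contribute to $V_k$.

Denote the three planets by $i,j,l$, in any order. We compute the contribution $V_{k,l}$ of the pairs $(i,l)$ and $(j,l)$, so that $V_k$ is the sum over the three choices of $l$. The $m$-th Fourier coefficient of $\psi\mapsto|a e^{\ii\psi}-s|^{-1}$ is
\begin{equation}\label{eq:laplace}
F_m(a,s)=\frac1{\max(a,s)}\sum_{h\geq0}A_hA_{h+|m|}\,\alpha^{2h+|m|},\qquad\alpha=\frac{\min(a,s)}{\max(a,s)},
\end{equation}
where $A_h=4^{-h}\binom{2h}h\in[\frac1{2h+1},1]$. Let $F=F_{k_i}(a_i,\cdot)$ and $\tilde F=F_{k_j}(a_j,\cdot)$. A prime denotes $s\,\partial_s$, and these functions are evaluated at $s=a_l$. If $x_l=s_le^{\ii\vartheta_l}$, then, to first order in $z_l$,
\[
F(s_l)e^{\ii k_i(\lambda_i-\vartheta_l)}=e^{\ii k_i(\lambda_i-\lambda_l)}\Big[F+\sqrt{2/\Lambda_l}\,\big(u_+\bar z_le^{\ii\lambda_l}+u_-z_le^{-\ii\lambda_l}\big)\Big],\qquad u_\pm=\mp k_iF-\tfrac12F'.
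\]
The three terms have frequencies $\sigma$, $\sigma+\omega_l$ and $\sigma-\omega_l$, where $\sigma=k_i(\omega_i-\omega_l)$. The same formulas hold for the pair $(j,l)$, with $\tilde F$, $\tilde u_\pm$ and $-\sigma$.

Put $Z=k_iF\tilde F'-k_j\tilde FF'$. Since $\partial_{\Lambda_l}F=2F'/\Lambda_l$ and $\partial_{\Lambda_l}\omega_l=-3\omega_l/\Lambda_l$, we obtain
\[
V_{k,l}=\frac{m_im_jm_l^2}{\Lambda_l}\left[\frac{3\omega_lk_ik_jF\tilde F}{\sigma^2}+\frac{2Z}\sigma-\frac{2u_-\tilde u_+}{\omega_l-\sigma}-\frac{2u_+\tilde u_-}{\omega_l+\sigma}\right].
\]
The first two terms come from the bracket in $(\lambda_l,\Lambda_l)$, and the last two from the bracket in $z_l$. This simplifies to
\begin{equation}\label{eq:Vkl}
V_{k,l}=\frac{m_im_jm_l}{a_l^2(\sigma^2-\omega_l^2)}\left[F'\tilde F'-\Big(1+\frac{3\omega_l^2}{\sigma^2}\Big)k_ik_jF\tilde F-\frac{2\omega_l}\sigma Z\right].
\end{equation}

Let $\alpha,\alpha'<1$ be the ratios of the consecutive radii of the three planets. Suppose first that $i<l<j$, with $k_i=p$ and $k_j=q$. By \eqref{eq:laplace} we have $F,\tilde F,\tilde F'>0$ and $F'<0$. Moreover $\sigma>0$ and $\sigma\asymp|k|$. So the three terms in the bracket of \eqref{eq:Vkl} are all negative, and
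\[
c|k|^{-2}\alpha^p\alpha'^q\le|V_{k,l}|\le C\alpha^p\alpha'^q.
\]
The other two choices of $l$ contribute $O(\alpha^{p+2q}\alpha'^q)$ and $O(\alpha^p\alpha'^{2p+q})$, which are exponentially smaller. Thus $V_k$, which is real, satisfies the same two-sided bound.

It follows that $cN^{-2}w_1\le|A|\le Cw_1$ and $cN^{-2}w_2\le|B|\le Cw_2$. In any $C^s$ norm, the higher multiples of $k^1$ and of $k^2$ contribute $O(w_1^2)$ and $O(w_2^2)$ respectively. By (L2), the remaining harmonics contribute $O(e^{-cN^2})$.
\end{proof}

\section{A horseshoe for the resonant Hamiltonian}\label{sec:horseshoe}

We denote by $\tau$ the time of the flow of $\cH$. It corresponds to $\rho t$.

\begin{proposition}\label{prop:horseshoe}
For $N$ large there are an energy $E$, an arbitrarily small local section $\Sigma$ of the flow of $\cH$ with coordinates $(\xi,\zeta,\cH)$, and two return maps $F_\pm$ to $\Sigma$ (not necessarily first returns), with the following properties on the level $\cH=E$.
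\begin{enumerate}
\item We have $F_\pm(\xi,\zeta)=(\xi',\zeta')$ if and only if $(\xi,\zeta')=\Psi_\pm(\xi',\zeta)$. The maps $\Psi_\pm$ are smooth on $[-2,2]^2$, and $|\Psi_\pm|,\|D\Psi_\pm\|\le1/10$ for the maximum norm.
\item Let $P_\pm$ be the hyperbolic periodic orbit through the fixed point of $F_\pm$, and let $\ell_\pm$ be the time average of $\ell(I)$ on $P_\pm$. Then $\ell_-<\ell_+$.
\item The periods $T_\pm$ of $P_\pm$ satisfy $T_\pm\,k\cdot g\notin2\pi\ZZ$ whenever $0<|k|\le9$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a transverse homoclinic orbit.} The matrix $D/N^2$ converges to a positive definite matrix $\hat D$. The signs of the entries of $k^1$ and $k^2$ show that $\beta=\hat D_{12}/\hat D_{11}<0$. Measure $I$ in units of $\sqrt{|A|}/N$, divide $\cH$ by $|A|$, and rescale time accordingly. By Proposition \ref{prop:V}, the Hamiltonian becomes
\[
\cH_N(\theta_1,I)+\varepsilon_N\big(\cos\theta_2+o(1)\big),\qquad 0\neq\varepsilon_N=B/|A|\to0.
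\]
The integrable part $\cH_N$ converges smoothly to
\[
-\tfrac12\hat D_{11}(I_1+\beta I_2)^2\pm\cos\theta_1-\tfrac12D'I_2^2,\qquad D'=\det\hat D/\hat D_{11}>0.
\]
The first two terms form a pendulum. Let $\theta_1(s)$ be a separatrix along which $\theta_1$ increases by $2\pi$. On it we have $\theta_2=\beta\theta_1(s)+\nu s+\phi$, where $\nu=-D'I_2$ and $\phi$ is a constant.

For large $\nu$ we can use $\theta_2$ as time on each energy level. This gives a periodic perturbation of a system with one degree of freedom. Its Melnikov function, the first order variation of the energy of the pendulum, is up to sign
\[
\mathcal M(\phi)=\Re\Big(e^{\ii\phi}\int_\RR e^{\ii\nu s}\,\frac d{ds}e^{\ii\beta\theta_1(s)}\,ds\Big).
\]
Since $\beta\neq0$, the integral is the Fourier transform of a nonzero, exponentially decaying function. It is therefore analytic in $\nu$ and not identically zero. Fix a compact interval of large values of $\nu$ on which it does not vanish. There $\mathcal M$ has simple zeros.

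Melnikov's theorem \cite{HM} states that, near a simple zero of $\mathcal M$, the perturbed hyperbolic periodic orbit has a transverse homoclinic orbit, as soon as the perturbation is small and nonzero. The threshold is uniform for smoothly convergent families. So, for large $N$ and all energies in an interval, there is a hyperbolic periodic orbit $P_0$ with a transverse homoclinic orbit close to the separatrix.

\emph{Step 2: the excess of $\ell$.} Let $\ell_0$ be the average of $\ell$ on $P_0$. Let $\Delta$ be the limit of the integral of $\ell-\ell_0$ along the homoclinic orbit, between crossings of a section of $P_0$ in the distant past and future. The convergence is exponential, uniformly in $N$. Hence, in the rescaled variables,
\[
\lim_{N\to\infty}\frac\Delta N=\Big(\lim_{N\to\infty}\frac{\ell_1}N\Big)\int_\RR(I_1+\beta I_2)\,ds=-\frac{2\pi}{\hat D_{11}}\lim_{N\to\infty}\frac{\ell_1}N.
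\]
Now $\ell_1=p_1/\omega_1-(p_1+q_1)/\omega_2+q_1/\omega_3$, and $\omega_2$ is the mean of $\omega_1$ and $\omega_3$ with weights $p_1$ and $q_1$. The function $1/\omega$ is strictly convex, so $\ell_1/N$ has a positive limit. Thus $\Delta\ne0$ for large $N$.

The rescaled period of $P_0$ is close to $2\pi/\nu$, so it is a nonconstant continuous function of the energy. We now fix $N$ large, in particular so large that $|a_j-a_j^0|<\delta/2$ and that (L3) and the conclusion of Lemma \ref{lem:secular} hold. We return to the time $\tau$. Choose $E$ so that the period $T_0$ of $P_0$ satisfies $T_0\,k\cdot g\notin\pi\mathbb Q$ for $0<|k|\le9$.

\emph{Step 3: the return maps.} Let $F$ be the Poincar\'e map of $P_0$. Choose coordinates in which its local unstable and stable manifolds are $\{\zeta=0\}$ and $\{\xi=0\}$, and in which $[-2,2]^2$ is as small a neighborhood of the fixed point as we wish. Let $F_h$ be the transition map along the homoclinic orbit. By transversality and the inclination lemma, the maps $F^j$ and $F^j\circ F_h\circ F^j$ have the form of item 1, with maps $\Psi$ which tend to zero in $C^1$ as $j\to\infty$ \cite{Shilnikov,Moser}.

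The first map gives the periodic orbit $P_0$. The second gives a periodic orbit $P_j$ of period $2jT_0+\mathrm{const}+o(1)$, along which the integral of $\ell-\ell_0$ tends to a nonzero limit by Step 2. By equidistribution, the period of $P_j$ satisfies item 3 for a set of integers $j$ of density one. Fix a large $j$ in this set, and label $P_0$ and $P_j$ so that $\ell_-<\ell_+$.
\end{proof}

From now on, constants may depend on all these choices, but not on $\rho$.

\section{Shadowing in a Poincar\'e section}\label{sec:shadowing}

We now show that the true flow can follow $F_+$ or $F_-$ at will. Let $G_0=\sqrt M\rho^{-5}$. Let $\cU$ be the region where $(\theta,I)$ lies in a fixed compact neighborhood of the orbit segments which define $F_\pm$, and where
\begin{equation}\label{eq:U}
|z|\le C_0\rho,\qquad|\cH-E|\le C_0\rho,\qquad|J|\le\rho^3,\qquad|G-G_0|\le1,\qquad|\ee|\le2.
\end{equation}
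The constant $C_0$ is chosen in Lemma \ref{lem:confine}. In $\cU$ we have
\begin{equation}\label{eq:sizes}
\pp=\rho^{-10}(1+O(\rho^5)),\qquad U\le3,\qquad \frac1r=O(\rho^{10}),\qquad 0<\dot v=O(\rho^{15}),\qquad\frac{d\ee}{dv}=O(\rho^{21}).
\end{equation}
We lift $\varphi$ and $v$ to real variables and introduce the weights
\[
\tilde J=\rho^{-2}J,\qquad\tilde\varphi=\rho^2\varphi,\qquad\tilde\ee=\rho^{-24}\ee,\qquad\tilde v=\rho^{-3}v.
\]

\begin{lemma}\label{lem:product}
In $\cU$, in the coordinates $(\theta,I,z,\tilde J,\tilde\varphi,G,\tilde\ee,\tilde v)$ and in the time $\tau=\rho t$, the vector field of $H$ is $O(\rho)$-close in $C^1$ to the following one: $(\theta,I)$ follows the flow of $\cH$, $dz/d\tau=\ii Sz$, and the other variables are constant.
\end{lemma}

\begin{proof}
For the vector field of $\overline H$ this follows from Taylor's formula, because $\overline H$ is even in $z$ and $z=O(\rho)$. Note that $d\tilde\varphi/d\tau=\rho\,\partial_J\overline H$.

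The remainder of Lemma \ref{lem:nf} and the term $\rho\Phi=O(\rho^{31})$ add $O(\rho^{28})$ to the equations of the inner variables and of $G$. By \eqref{eq:sizes}, $d\tilde v/d\tau$ and $d\tilde\ee/d\tau$ are $O(\rho^{11})$. Differentiating any of these terms costs at most a factor $\rho^{-2}$, which is due to $\tilde\varphi$.
\end{proof}

A \emph{step of type $\pm$} is a piece of solution which starts on $\Sigma$, with $(\xi,\zeta)$ in the domain of $F_\pm$, and ends at the corresponding return to $\Sigma$. It lasts a time $t\asymp\rho^{-1}$.

Write $\mathbf c=(\cH,z,\tilde J,\tilde\varphi,G,\tilde\ee,\tilde v)$, with the Euclidean norm. A curve in $\cU$ lying over $\Sigma$ is \emph{horizontal} if it is a $C^1$ graph over $\xi\in[-1,1]$ with
\[
|\zeta|\le1,\qquad|d\zeta/d\xi|\le1,\qquad|d\mathbf c/d\xi|\le\rho^{1/2}.
\]
Along such a curve, $v$ varies by $o(\rho^3)$ and $\ee$ by $o(\rho^{24})$. We can therefore choose the type of the next step according to the state of the last planet, simultaneously for the whole curve.

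\begin{lemma}\label{lem:step}
Fix a horizontal curve and a sign. Suppose that the steps of this type issued from the curve stay in $\cU$. Then the endpoints of the steps issued from some subarc form a horizontal curve.
\end{lemma}

\begin{proof}
Let $\zeta=\gamma(\xi)$ be the projection of the curve. For each $\xi'\in[-2,2]$, the contraction principle gives a unique solution of $(\xi,\zeta')=\Psi_\pm(\xi',\gamma(\xi))$. It satisfies $|\zeta'|\le1/10$, $|d\xi/d\xi'|\le1/10$ and $|d\zeta'/d\xi'|\le1/10$.

By Lemma \ref{lem:product} and Gronwall's inequality, the $(\xi,\zeta)$ components of the true return map along this arc differ from those of $F_\pm$ by $O(\rho^{1/2})$ in $C^1$. So the image contains a graph over $[-1,1]$ with $|\zeta'|\le1$, $|d\zeta'/d\xi'|\le1$ and $|d\xi/d\xi'|\le1/2$.

The matrices $e^{\ii\tau S}$ are unitary, and $z=O(\rho)$. So the derivative with respect to $\xi$ of the new value of $\mathbf c$ is at most $\rho^{1/2}+O(\rho)\le 2\rho^{1/2}$. Its derivative with respect to $\xi'$ is then at most $\rho^{1/2}$.
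\end{proof}

\begin{lemma}\label{lem:block}
Consider $m$ consecutive steps of the same type $\pm$ in $\cU$. During the $j$-th of them, the distance from $(\theta,I)$ to $P_\pm$ is $O(\rho+10^{-\min(j,m-j)})$.
\end{lemma}

\begin{proof}
Let $d_j$ be the distance from the $j$-th starting point $(\xi_j,\zeta_j)$ to the fixed point of $F_\pm$. We have $(\xi_j,\zeta_{j+1})=\Psi_\pm(\xi_{j+1},\zeta_j)+O(\rho)$. Hence $d_j\le\frac1{10}\max(d_{j-1},d_j,d_{j+1})+O(\rho)$ for $1<j<m$. Iterating gives the bound on $d_j$, and Lemma \ref{lem:product} extends it to the whole step.
\end{proof}

\begin{lemma}\label{lem:initial}
There is a horizontal curve $\Gamma_0$ of circular initial conditions satisfying item 1 of Theorem \ref{thm:main}. On this curve $\cH=E$, $J=0$, $G=G_0$, $\ee=0$ and $|z|\le C_1\rho$, where $C_1$ does not depend on $C_0$.
\end{lemma}

\begin{proof}
The inner Jacobi vectors and velocities are obtained from $(x_j,y_j/m_j)$ by a linear map which is $O(\rho)$-close to the identity. So, in the variables of Lemma \ref{lem:nf}, the circular initial conditions of the inner planets form a graph $z=Z_\rho(\Lambda,\lambda)$ with $\|Z_\rho\|_{C^1}=O(\rho)$.

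On this graph, take the curve over $\Sigma$ given by $\zeta=0$, $\cH=E$, $J=0$ and $\varphi=\varphi^0$. By (L3), and since $\Sigma$ is as small as we wish, we can choose the constant $\varphi^0$ so that the longitudes are $\delta/2$-close to the prescribed ones. Finally set $G=G_0$, $\ee=0$ and $v=\lambda_n^0$. Then $|d\mathbf c/d\xi|=O(\rho)$.
\end{proof}

\section{Computation of the drift}\label{sec:drift}

A \emph{stage} is a sequence of consecutive steps in $\cU$ during which $v$ increases by at most $3\pi$ and the type changes at most twice. We allow the last step to be unfinished, so an initial part of a stage is again a stage. We write $\epsilon(v)\in\{+,-\}$ for the type of the current step. The estimates below do not depend on the duration of the stage.

\subsection{Averages along a stage}

\begin{lemma}\label{lem:cohom}
There are smooth functions $S_\pm(\theta,I,z,\tilde J,\rho)$ such that, along solutions in $\cU$,
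\[
\langle Q_2\rangle=\frac{dS_\pm}{d\tau}+O\Big(\rho^{10}+\operatorname{dist}\big((\theta,I),P_\pm\big)^{10}\Big).
\]
\end{lemma}

\begin{proof}
Regard $\rho$ as a variable. In the time $\tau$, the equations of $\overline H$ for $(\theta,I,z,\tilde J,\rho)$ define a vector field $\mathcal Y$ which is analytic up to $\rho=0$ and commutes with $z\mapsto e^{\ii\psi}z$. The circle $P_\pm\times\{0\}$ is a periodic orbit of $\mathcal Y$. Its normal Floquet multipliers are a real pair $\varsigma^{\pm1}$ with $|\varsigma|>1$, the number $1$ with some multiplicity, and the numbers $e^{\ii T_\pm g_j}$ together with their conjugates.

We solve $\mathcal YS_\pm=\langle Q_2\rangle$ by Taylor expansion in the normal variables, among functions with the symmetry \eqref{eq:charge}. At degree $m$, this is an inhomogeneous linear differential equation along the circle, with periodic coefficients. Its Floquet multipliers have the form
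\[
\varsigma^{b}e^{\ii T_\pm k\cdot g},\qquad b\in\ZZ,\quad|k|\le m,\quad\Big|\sum k_j\Big|=2.
\]
For $m\le9$ none of them equals $1$. Indeed the modulus is not $1$ if $b\ne0$, and item 3 of Proposition \ref{prop:horseshoe} applies if $b=0$. So there is a periodic solution at each degree up to $9$.

Multiply the resulting polynomial by a cutoff function. Then $\langle Q_2\rangle-\mathcal YS_\pm$ vanishes to order $10$ on the circle. It remains to note that in $\cU$ we have $z,\tilde J=O(\rho)$, and that the true vector field differs from $\mathcal Y$ by $O(\rho^{28})$.
\end{proof}

\begin{lemma}\label{lem:averages}
Let $W$ be a function along a stage, with $W=O(1)$ and $dW/dv=O(1)$. Then, integrating over the stage,
\begin{gather}
\int W\,Q_2\,dv=O(\rho^{10}),\qquad\int W\,\partial_\varphi Q\,dv=O(\rho^{10}),\label{eq:av1}\\
\int W\,\big(Q_0-Q_*-\rho\,\ell_{\epsilon(v)}\big)\,dv=O(\rho^2).\label{eq:av2}
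\end{gather}
\end{lemma}

\begin{proof}
Put $\psi=W\dot v$. By \eqref{eq:kepler}--\eqref{eq:e} and \eqref{eq:sizes}, the supremum and the total variation of $\psi$ are $O(\rho^{15})$, and $\int|\psi|\,dt=O(1)$.

Let $f$ be $Q_0$, $Q_2$, or one of their derivatives in $\varphi$. Lemma \ref{lem:nf} gives $f-\langle f\rangle=dS_f/dt+O(\rho^{31})$. Integrating by parts, we get
\[
\int W(f-\langle f\rangle)\,dv=O(\rho^{15}).
\]
This proves the second estimate of \eqref{eq:av1}, the factors $e^{\pm2\ii v}$ being absorbed in $W$. It also allows us to replace $Q_0$ and $Q_2$ by their averages in the other two estimates.

Split the stage into at most three blocks of steps of the same type, and apply Lemma \ref{lem:cohom} on each block. The term $\rho^{-1}dS_\pm/dt$ contributes $O(\rho^{14})$ after an integration by parts. By Lemma \ref{lem:block}, the error term is $O(\rho^{10})$ plus a term which decays geometrically from the two ends of the block. The latter has integral $O(\rho^{-1})$ with respect to $t$, so it contributes $O(\rho^{14})$. So does an unfinished step. This proves \eqref{eq:av1}.

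By \eqref{eq:Q0}, it remains to show that $\int\psi\,(\ell(I)-\ell_\pm)\,dt=O(\rho)$ on each block. Freezing $\psi$ on each step costs $O(\rho^{-1})$ times its total variation, that is $O(\rho^{14})$. The function $\ell-\ell_\pm$ has zero mean on $P_\pm$. So its integral in $t$ over the $j$-th step is $O(\rho^{-1}(\rho+d_j))$, with $d_j$ as in Lemma \ref{lem:block}. Summing over $j$ gives $O(\rho)+O(\rho^{14})$.
\end{proof}

\subsection{Stability of the inner planets}

\begin{lemma}\label{lem:confine}
The constant $C_0$ can be chosen so that the following holds for small $\rho$. Suppose a solution issued from $\Gamma_0$ performs at most $\rho^{-45/2}$ stages, in a time at most $\rho^{-L}$. Then it satisfies the first four inequalities of \eqref{eq:U} with their right-hand sides divided by $2$.
\end{lemma}

\begin{proof}
By \eqref{eq:H} and Lemma \ref{lem:nf}, we have $\dot J=\rho\mu M\,\partial_\varphi\Phi+O(\rho^K)$. That is,
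\[
dJ=\frac{\rho\mu M}{G\pp}\Big[U\,\partial_\varphi Q+O(\rho^{10})\Big]dv+O(\rho^K)\,dt.
\]
The prefactor here and in \eqref{eq:G} is of order $\rho^{16}$, and $\partial_vQ$ involves only $Q_2$. By \eqref{eq:av1}, each stage changes $J$ and $G$ by $O(\rho^{26})$, apart from the last term above. That term contributes $O(\rho^{K-L})=O(\rho^{30})$ in total. Hence
\[
J=O(\rho^{7/2}),\qquad G-G_0=O(\rho^{7/2}).
\]
By (L1), $\sum\Lambda_j$ is an affine function of $J$. The conservation of \eqref{eq:C} then gives $|z|^2=|z(0)|^2+O(\rho^{7/2})$, so $|z|\le2C_1\rho$.

The last two terms of \eqref{eq:H} are $O(\rho^{10})$. The conservation of energy and \eqref{eq:Hbar} therefore give $|\cH-E|\le C_2\rho$, where $C_2$ depends on $C_1$ but not on $C_0$. We take $C_0=4C_1+2C_2$.
\end{proof}

\subsection{Variation of the outer eccentricity}

Put
\[
\kappa=\rho^{21},\qquad\eta=(\ell_+-\ell_-)\rho^{22},\qquad Q_-=Q_*+\rho\,\ell_-.
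\]

\begin{proposition}\label{prop:gain}
Suppose that $\ee=e\,e^{\ii\varpi}+O(\rho^{24})$ at the beginning of a stage, with $0\le e\le1$, and let $f=v-\varpi$. During the stage, $\ee$ changes by $O(\kappa)$, and
\begin{equation}\label{eq:gain}
\Re(\ee\,e^{-\ii\varpi})=e-3\kappa Q_-\!\int(1+e\cos f)^2\sin f\,df-3\eta\!\int_{\epsilon=+}\!(1+e\cos f)^2\sin f\,df+O(\rho\eta).
\end{equation}
The integrals run from the beginning of the stage to the current time.
\end{proposition}

\begin{proof}
The first claim follows from \eqref{eq:sizes}. It implies that $U=1+e\cos f+O(\kappa)$. In \eqref{eq:e}, the prefactor is $\kappa(1+O(\rho^5))$. By Lemma \ref{lem:averages}, we may drop $Q_2$ and replace $Q_0$ by $Q_*+\rho\,\ell_{\epsilon(v)}$, with a total error $O(\kappa\rho^2)=O(\rho\eta)$. It remains to use $\Re(\ii e^{\ii f})=-\sin f$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:detailed}}\label{sec:proof}

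\subsection{Proof of Theorem \ref{thm:detailed}}

Starting from $\Gamma_0$, we apply Lemma \ref{lem:step} finitely many times. At the beginning of each stage we pick a point of the current horizontal curve, and define $e$ and $\varpi$ by $\ee=e\,e^{\ii\varpi}$ at that point. If $e=0$, then $\varpi$ is arbitrary. Proposition \ref{prop:gain} then applies to every point of the curve.

One step changes $v$ by $O(\rho^{14})$, and $v$ varies by $o(\rho^3)$ along a horizontal curve. So we can change the type, or end the stage, at any prescribed value of $f$, with an error $O(\rho^3)$. Such errors are absorbed by the last term of \eqref{eq:gain}. We first describe the construction as long as the solutions stay in $\cU$, and then check that they do.

\medskip\noindent\emph{First part: from $e=0$ to $e=1/2$.} While $e<1/2$, we use stages in which $f$ increases by $2\pi$. We choose the type $+$ exactly when $\sin f<0$. The first integral in \eqref{eq:gain} vanishes over a full turn, and
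\[
-\int_{-\pi}^0(1+e\cos f)^2\sin f\,df=2+\tfrac23e^2\geq2.
\]
So each stage increases $e$ by at least $5\eta$. Once $e\ge1/2$, we add one stage of type $-$ which ends at $f\equiv\pi$ modulo $2\pi$. Throughout this part, $U\geq1/3$.

\medskip\noindent\emph{Second part: up to $e=1-2\eta$.} From now on $e\ge1/3$. During a stage, the argument of $\ee$ therefore changes by $O(\kappa)$, and $|\ee|=\Re(\ee\,e^{-\ii\varpi})+O(\kappa^2)$. We can thus let each stage run from $f=-\pi$ to $f=\pi$, up to $O(\rho^3)$.

We choose the type $+$ on $[-\pi,f_1]$ and the type $-$ afterwards. By \eqref{eq:gain}, a suitable $f_1\in[-\pi,0]$ produces any prescribed increment of $e$ in $[0,6\eta]$, with an error $O(\rho\eta)$. We prescribe the increment $\min(6\eta,\,1-2\eta-e)$, and repeat until
\[
|e-(1-2\eta)|\le\eta/10.
\]

We claim that $U\geq\eta$ during these stages. Consider a time at which $U\le\rho$. Then $0\le1-e\le1+e\cos f=O(\rho)$. Hence the term of \eqref{eq:gain} which contains $Q_-$ is
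\begin{equation}\label{eq:far}
\frac{\kappa Q_-}e\Big[(1+e\cos f)^3-(1-e)^3\Big]+O(\kappa\rho^3)=O(\rho\eta).
\end{equation}
The next term is at most the prescribed increment, up to $O(\rho\eta)$. So $|\ee|\le1-\eta$, and $U\geq1-|\ee|\geq\eta$, as claimed.

\medskip\noindent\emph{Last stage.} We choose $f_1$ for the increment $4\eta$, and keep the type $-$ from then on. At times when $f\le0$ and $U\le\rho$, both integral terms of \eqref{eq:gain} are $O(\rho\eta)$. So again $U\ge\eta$ while $f\le0$.

At $f=\pi$ we would have $U=O(\kappa)$. There is therefore a first time $t_1$ with $f\in(0,\pi)$ and $U=\rho$, and at that time $\dot r\ge0$. After $t_1$, and as long as $U\le\rho$, the angle $f$ stays close to $\pi$. Then \eqref{eq:gain} and \eqref{eq:far} give $|\ee|\geq1+\eta$, and \eqref{eq:kepler} gives
\[
\dot r^2\geq\frac M\pp\big(|\ee|^2-1\big)\geq c^2\rho^{32}.
\]
Thus $\dot r\geq c\rho^{16}$, and the inequality $U\le\rho$ persists. In particular $r\ge\rho^{-11}/2$. We add steps of type $-$ until every remaining solution has passed its time $t_2=t_1+\rho^{-n-53}$.

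\medskip\noindent\emph{The solutions stay in $\cU$.} Up to a possible first exit from $\cU$, the construction uses $O(\eta^{-1})=O(\rho^{-22})$ stages, and $|\ee|\le1+O(\kappa)$. Before $t_1$ we have $U\geq\eta$. By \eqref{eq:kepler}, each stage then takes a time $O(\rho^{-15}\eta^{-2})=O(\rho^{-59})$. Hence $t_1=O(\rho^{-81})$, and the total time is less than $\rho^{-L}$.

Lemma \ref{lem:confine} shows that none of the inequalities \eqref{eq:U} can become an equality. By Lemma \ref{lem:product}, during each step $(\theta,I)$ stays $O(\rho)$-close to one of the orbit segments which define $F_\pm$. So there is no exit from $\cU$, and every application of Lemma \ref{lem:step} is justified.

We have obtained a finite nested sequence of nonempty subarcs of $\Gamma_0$. Any point of the last one gives the required solution. Item 1 of the theorem follows from \eqref{eq:U} and \eqref{eq:sizes}, since the change of variables of Lemma \ref{lem:nf} is $O(\rho)$-close to the identity. \qed

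\subsection{Proof of Theorem \ref{thm:main}}

Let $\cI=\sum\mathsf m_j|q_j|^2$ be the moment of inertia. Along the solution of Theorem \ref{thm:detailed} we have $\cI=\rho\mu r^2+O(\rho)$. With $T=t_2-t_1=\rho^{-n-53}$ and $w=\rho^{17}$, we get, for small $\rho$,
\begin{equation}\label{eq:open}
\cI(t_1)>4\,\cI(0),\qquad\sqrt{\cI(t_2)}-\sqrt{\cI(t_1)}>4wT.
\end{equation}
Moreover $w^3T=\rho^{-n-2}$, whereas the constant $C_*$ of Lemma \ref{lem:escape} is $O(\rho^{-n})$.

The conditions \eqref{eq:open} are open. So they hold on a neighborhood $\mathcal W$ of the initial condition in the phase space of the spatial problem. We shrink $\mathcal W$ so that $\cI$ varies on it by less than a factor $2$. By Lemma \ref{lem:escape}, every solution issued from $\mathcal W$ satisfies
\[
\sqrt{\cI(t)}\geq2\sqrt{\cI(0)}+w(t-t_1)\qquad\text{for }t\geq t_2,
\]
as long as it is defined. Such a solution does not return to $\mathcal W$ after $t_2$, and its size grows at least linearly. \qed

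\appendix

\section{A criterion for escape}\label{app:escape}

The next lemma turns a growth estimate on a finite time interval into one for all later times. It is a quantitative statement in the spirit of Marchal and Saari \cite{MS}. The proof uses the convex function of Graf \cite{Graf}, in the way it is used in scattering theory \cite{Derezinski}.

\begin{lemma}\label{lem:escape}
Consider \eqref{eq:newton} with total mass $M$ and smallest mass $\mathsf m$. Let $\vartheta=\mathsf m/(10M)$ and $C_*=M^{3/2}\,\mathsf m\,\vartheta^{-n-1}$. Suppose that $t_2=t_1+T$ and $w>0$ satisfy
\[
\sqrt{\cI(t_2)}-\sqrt{\cI(t_1)}\geq4wT,\qquad w^3T\geq C_*.
\]
Then $\sqrt{\cI(t)}\geq\sqrt{\cI(t_1)}+w(t-t_1)$ for all $t\geq t_2$ at which the solution is defined.
\end{lemma}

\begin{proof}
Let $P$ be a partition of the bodies into $|P|$ clusters $A$, with masses $\mathsf m_A$ and centers of mass $c_A$. Set $\cI_P=\sum_A\mathsf m_A|c_A|^2\le\cI$, and
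\[
R(t)=w(t-t_1+T),\qquad f_P=\big(\cI_P+\vartheta^{|P|}R^2\big)^{1/2},\qquad f=\max_Pf_P.
\]
Then $\sqrt\cI\le f\le\sqrt\cI+R$.

Suppose that $P$ attains the maximum at some time, and let $s^2=\vartheta^{|P|}R^2/\mathsf m$. Comparing $P$ with the partition into single bodies gives $\cI-\cI_P\le\mathsf ms^2$. So every body is within distance $s$ of the center of its cluster. Comparing $P$ with the partition in which two clusters $A$ and $B$ are merged gives
\[
M|c_A-c_B|^2\geq\frac{\mathsf m_A\mathsf m_B}{\mathsf m_A+\mathsf m_B}|c_A-c_B|^2\geq(\vartheta^{-1}-1)\,\mathsf ms^2\geq9Ms^2.
\]
Bodies in different clusters are therefore at distance at least $s$. Internal forces cancel, so $|\ddot c_A|\le M/s^2$. Since $f_P$ is a Euclidean norm of $((c_A)_A,R)$ and $\ddot R=0$, we get
\[
\ddot f_P\geq-\Big(\sum_A\mathsf m_A|\ddot c_A|^2\Big)^{1/2}\geq-\frac{C_*}{R^2}.
\]
At every time, $f$ is thus touched from below by a smooth function which satisfies this inequality there. Hence $\ddot f\geq-C_*/R^2$ in the sense of distributions.

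After $t_1$, the slope of $f$ can therefore decrease by at most $\int_{t_1}^\infty C_*R^{-2}\,dt=C_*/(w^2T)\le w$. Its mean slope on $[t_1,t_2]$ is at least $3w$. So $\dot f\geq2w$ almost everywhere after $t_2$, and
\[
\sqrt{\cI(t)}\geq f(t)-R(t)\geq\sqrt{\cI(t_2)}-2wT+w(t-t_2)\geq\sqrt{\cI(t_1)}+w(t-t_1).\qedhere
\]
\end{proof}

\end{document}
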